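\documentclass[11pt,a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\usepackage[a4paper,margin=3cm]{geometry}

\newcounter{theoremintro}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremi}[theoremintro]{Theorem}
\newtheorem{corollaryi}[theoremintro]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{definitioni}[theoremintro]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\setlist{nosep}
\setenumerate[1]{label=\textup{(\arabic*)}}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
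\newcommand{\cU}{\mathcal U}
\newcommand{\bN}{\mathbf N}
\newcommand{\e}{\varepsilon}
\newcommand{\acts}{\curvearrowright}
\newcommand{\vt}{\mathbin{\bar\otimes}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cstar}{$\mathrm{C}^*$}
\newcommand{\wstar}{$\mathrm{W}^*$}

\title{Twisted traces and the classification of amenable actions on tracially complete \cstar-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We classify all actions of a countable amenable group $G$ on separable unital nuclear $\cZ$-stable \cstar-algebras up to cocycle conjugacy of their uniform tracial completions.
Nothing is assumed about outerness, the trace simplex, or the action on traces.
The invariant is a $G$-graded operator system with a $G$-action, built from twisted traces.
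It reduces to the characteristic invariant of Jones and Ocneanu when the trace is unique, and to the action on the trace simplex when the action is strongly outer, but in general it contains further information.
The theorem follows from a classification of cocycle morphisms by completely positive maps, which also covers amenable actions of non-amenable groups.
\end{abstract}

\tableofcontents

\addcontentsline{toc}{section}{Introduction}
\section*{Introduction}

The purpose of this article is to classify actions of amenable groups on the tracial completions of nuclear $\cZ$-stable \cstar-algebras, without any freeness assumption.
The model for such a result is the classification of actions on the hyperfinite II$_1$ factor $\cR$ by Connes \cite{Co75,Co77}, Jones \cite{Jo} and Ocneanu \cite{Oc}.
Their theorem has two halves.
First, outer actions of a countable amenable group are unique up to cocycle conjugacy.
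Second, an arbitrary action is determined by its \emph{characteristic invariant}.
This records the subgroup acting by inner automorphisms, together with the scalars that appear when the implementing unitaries are multiplied and translated.
The theory was extended to injective von Neumann algebras with non-trivial center in \cite{JT,ST}.

For a \cstar-algebra $A$ with many traces, the role of the weak closure is taken over by the uniform tracial completion $\M_A$ of Ozawa \cite{Oz}.
It is the first layer in the modern approach to classification, the second being a $K$-theoretic lifting problem.
If $A$ is separable, unital, nuclear and $\cZ$-stable, then $\M_A$ is determined by the trace simplex $T(A)$ \cite[Theorem A]{CCEGSTW}.
Szab\'o and Wouters \cite{SW} prepared the ground for a dynamical version, continuing \cite{CETWW,GHV}.
They showed that equivariant uniform property Gamma allows one to pass from single traces to all traces at once, and they named classification as the intended application.
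Their hypothesis is now known to be automatic, by work of OpenAI \cite{OAI} and Gardella \cite{Ga1}.
Gardella \cite{Ga2} then classified \emph{strongly outer} amenable actions of groups with the Haagerup property on unital, stably finite classifiable algebras.
The tracial layer of his proof, \cite[Proposition 4.3]{Ga2}, says that the completed action is determined by the action on $T(A)$.
This is the analog of the first half of the Connes--Jones--Ocneanu theorem.
As far as we know, no analog of the second half was available for general trace simplices, even for the group of order two.

The difficulty is that the inner part of an action varies with the trace, with no evident continuity.
Even an automorphism that is inner at every trace need not have implementing unitaries that converge when the traces do.
Example \ref{ex:continuum} gives a continuum of actions of $\mathbb Z/2$ that fix every trace and are inner at every extremal trace, but whose completions are pairwise not cocycle conjugate.
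So it is not enough to list the classical invariants one trace at a time.
Our solution is to give up the multiplication of implementing unitaries and to retain only the matrix order that they generate.

\begin{definitioni}
Let $\alpha:G\acts A$ be an action of a countable group on a unital \cstar-algebra with $T(A)\neq\emptyset$.
Consider the traces $\sigma$ for which $\alpha$ extends to $A_\sigma=\pi_\sigma(A)''$.
Averaging over the unitary group of $A_\sigma$ defines a completely positive map $E^\sigma$ from the algebraic crossed product of $A$ into $A_\sigma'\cap(A_\sigma\rtimes G)$.
We let $V(\alpha)$ be the closure of the range of $(E^\sigma)_\sigma$ in $\prod_\sigma A_\sigma\rtimes G$.
It is an operator system with a $G$-grading and a $G$-action.
A \emph{morphism} $V(\alpha)\to V(\beta)$ is a unital completely positive map that respects the gradings and the actions.
\end{definitioni}

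The details are in Section 1.
The part of $V(\alpha)$ in the neutral degree is the space of continuous affine functions on $T(A)$.
The bounded functionals on the part of degree $g$ are $\alpha_g$-twisted traces, meaning that $\rho(ab)=\rho(b\alpha_g(a))$.
Our main result is that this invariant is complete.

\begin{theoremi}\label{thm:B}
Let $G$ be a countable amenable group, and let $A$ and $B$ be separable unital nuclear $\cZ$-stable \cstar-algebras that admit traces.
Two actions $\alpha:G\acts A$ and $\beta:G\acts B$ have cocycle conjugate extensions to $\M_A$ and $\M_B$ if and only if $V(\alpha)\cong V(\beta)$.
Every isomorphism $V(\alpha)\to V(\beta)$ is induced by a cocycle conjugacy, which is unique up to approximate unitary equivalence.
The same holds for tracially amenable actions of arbitrary countable groups.
\end{theoremi}

For trivial $G$ this is \cite[Theorem A]{CCEGSTW}.
For strongly outer actions it gives the tracial result of \cite{Ga2}, and for a unique trace it gives the classification of all actions on $\cR$; see Remark \ref{rem:special}.
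We deduce it from a classification of maps in the framework of tracially complete \cstar-algebras.

\begin{theoremi}\label{thm:C}
Let $G$ be a countable group.
Let $\alpha$ and $\beta$ be actions of $G$ on factorial tracially complete \cstar-algebras $\M$ and $\cN$.
Suppose that $(\M,\alpha)$ is separable and amenable, and that $\beta$ is equivariantly McDuff.
Then $V$ induces a bijection from the approximate unitary equivalence classes of cocycle morphisms $(\M,\alpha)\to(\cN,\beta)$ onto the morphisms $V(\alpha)\to V(\beta)$.
\end{theoremi}

For the groups originally treated by Connes and Jones, we obtain more concrete statements.

\begin{corollaryi}\label{cor:D}
Let $\alpha$ and $\beta$ be as in Theorem \ref{thm:B}.
\begin{enumerate}
\item Let $G$ be cyclic, and let $S(\alpha)$ be the set of states $\rho$ on $A\rtimes_\alpha G$ with $\rho(ax)=\rho(xa)$ for $a\in A$ and $x\in A\rtimes_\alpha G$.
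The completed actions are cocycle conjugate if and only if there is an affine homeomorphism $S(\alpha)\cong S(\beta)$ that intertwines the actions of $G$ and of its dual group.
\item Let $G$ be finite.
The completed actions are conjugate if and only if some isomorphism $V(\alpha)\cong V(\beta)$ matches the images of the canonical unitaries $\lambda_g$, $g\in G$.
\end{enumerate}
\end{corollaryi}

The classical isomorphism theorems do not seem to suffice for Theorem \ref{thm:C}, since a morphism between the invariants need not be multiplicative.
We therefore prove existence and uniqueness theorems for von Neumann algebras directly in Section 2, without Rokhlin towers, model actions or direct integrals.
Both rest on a single almost invariant density, whose construction follows Connes' version of the Day--Namioka argument \cite{Co76}.
The passage from families of approximate intertwiners to a unitary is modeled on Haagerup's proof that injectivity implies hyperfiniteness \cite{Ha}.
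Square roots of F{\o}lner averages and random sums also drive \cite{OAI,Ga1}, and equivariant correspondences are used for flows in \cite{HM}.
Twisted traces appear in Ursu's description of traces on crossed products \cite{Ur}.
In Section 3 we prove the local-to-global principle that we need.
It is a variant of the one in \cite{SW}, and follows for arbitrary groups from the Hahn--Banach argument used in \cite{Oz,CCEGSTW}.
Section 4 contains the intertwining arguments, in the spirit of \cite{El,Sz}, and Section 5 the applications.
Apart from standard facts, we rely on Connes' hyperfiniteness theorem and, for Theorem \ref{thm:B} and Corollary \ref{cor:D}, on \cite[Theorem B]{Ga1}.

We stress that our results concern the tracial completions.
A classification of the actions on $A$ itself must combine $V(\alpha)$ with equivariant $KK$-theory, and we do not attempt this.
We also leave open the range of the invariant, which we expect to consist of an equivariant form of the noncommutative Choquet simplices of \cite{KS}.

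\section{Preliminaries}

\begin{notation}
We fix the following conventions.
\begin{itemize}[itemsep=2pt]
\item $G$ is a countable discrete group with neutral element $1$, and $\omega$ is a free ultrafilter on $\mathbb N$.
We write $K\Subset S$ if $K$ is a finite subset of $S$.
\item $\tr$ is the tracial state on $\cR$ or on a matrix algebra.
Actions are extended trivially to tensor products with $\cR$ or $\mathcal B(H)$, without a change of notation.
\item Given $\alpha:G\acts A$, we write $A[G]$ for the algebraic crossed product of finite sums $\sum_g a_g\lambda_g$.
If $A$ is a von Neumann algebra, then $A[G]$ carries the matrix order of the von Neumann algebra crossed product $A\rtimes G$.
\item $\widehat A=\{a\lambda_g\mid a\in\cU(A),\ g\in G\}$ is the semidirect product $\cU(A)\rtimes G$.
If $k=a\lambda_g$, then $k$ stands for its degree $g$ in the symbols $\beta_k$, $C_k$, $Z_k$, $E_k$ and $\lambda_k$.
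\end{itemize}
\end{notation}

We recall three classical inequalities; see \cite[Section I]{Co76}.
For positive integrable elements $h,h'$ of a semifinite von Neumann algebra, the Powers--St{\o}rmer inequality states that
\begin{equation}\label{eq:PS}
\|h^{1/2}-h'^{1/2}\|_2^2\leq\|h-h'\|_1.
\end{equation}
If both have trace one, then Connes' inequality together with \eqref{eq:PS} gives
\begin{equation}\label{eq:Connes}
\int_0^\infty\|1_{(t,\infty)}(h)-1_{(t,\infty)}(h')\|_2^2\,\mathrm dt\leq 2\|h-h'\|_1^{1/2}.
\end{equation}
Finally, $\|f(a)-f(b)\|_2\leq\|a-b\|_2$ for self-adjoint $a,b$ in a tracial von Neumann algebra and $1$-Lipschitz functions $f$.

\begin{definition}[cf.\ \cite{CCEGSTW}]
A \emph{factorial tracially complete \cstar-algebra} $(\M,X)$ consists of a unital \cstar-algebra $\M$ and a non-empty closed face $X\subseteq T(\M)$, such that $\|a\|_{2,X}=\sup_{\sigma\in X}\sigma(a^*a)^{1/2}$ is a norm in which the unit ball of $\M$ is complete.
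Separability and density in $\M$ always refer to this norm.
A \emph{tracial $G$-system} $(\M,X,\alpha)$ is such an algebra with an action $\alpha:G\acts\M$ that preserves $X$.
\end{definition}

We give $\widehat\M$ the complete metric $d$ with $d(a\lambda_g,b\lambda_g)=\|a-b\|_{2,X}$, in which elements of different degrees have distance $2$.

\begin{definition}[cf.\ \cite{Sz}]
A \emph{cocycle morphism} $(\M,X,\alpha)\to(\cN,Y,\beta)$ consists of a unital $*$-homomorphism $\varphi:\M\to\cN$ with $Y\circ\varphi\subseteq X$ and unitaries $u_g\in\cN$ such that
\[
u_{gh}=u_g\beta_g(u_h)\quad\text{and}\quad\varphi\circ\alpha_g=\Ad(u_g)\circ\beta_g\circ\varphi,\qquad g,h\in G.
\]
We identify it with the $*$-homomorphism $\Phi:\M[G]\to\cN[G]$, $a\lambda_g\mapsto\varphi(a)u_g\lambda_g$, which restricts to a contractive map $\widehat\M\to\widehat\cN$.
Invertible cocycle morphisms are \emph{cocycle conjugacies}.
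We call $\Phi$ and $\Psi$ \emph{approximately unitarily equivalent} if $\Psi$ is a pointwise limit on $\widehat\M$ of maps $\Ad(w)\circ\Phi$ with $w\in\cU(\cN)$.
\end{definition}

The unitaries $y_{a\lambda_g}=\varphi(a)u_g$ form the \emph{cocycle of $\Phi$}.
They satisfy
\begin{equation}\label{eq:cocycle}
y_{kl}=y_k\beta_k(y_l),\qquad k,l\in\widehat\M.
\end{equation}
Passing to $\Ad(w)\circ\Phi$ replaces $y_k$ by $wy_k\beta_k(w)^*$.

Invariant traces need not exist, and we use the following substitute.
Fix a probability measure $\nu$ on $G$ with full support and set $C_g=2/\nu(g)$.
A trace $\sigma\in X$ is \emph{tempered} if $\sigma\circ\alpha_g\leq C_g\sigma$ for all $g\in G$.
The tempered traces form a compact convex set $X_{\rm t}$.
Given $\sigma\in X$, put $T\sigma=\sum_g\nu(g)\,\sigma\circ\alpha_g$ and $\tilde\sigma=\sum_{n\geq0}2^{-n-1}T^n\sigma$.
Then $T\tilde\sigma\leq2\tilde\sigma$, and hence
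\begin{equation}\label{eq:tempered}
\tilde\sigma\in X_{\rm t}\quad\text{and}\quad\sigma\leq2\tilde\sigma.
\end{equation}

\begin{definition}\label{def:Wsystem}
A \emph{\wstar-system} $(N,\tau,\beta)$ is a von Neumann algebra $N$ with a faithful normal tracial state $\tau$ and an action $\beta:G\acts N$ such that $\tau\circ\beta_g\leq C_g\tau$ for all $g$.
Cocycle morphisms between \wstar-systems are required to be normal and trace-preserving.

We call $(N,\tau,\beta)$ \emph{amenable} if $N$ is injective with separable predual, and if for all $F\Subset G$ and $\e>0$ there is a finitely supported map $\mu:G\to Z(N)_+$ with
\begin{equation}\label{eq:weights}
\sum_{t\in G}\mu(t)=1\quad\text{and}\quad\sum_{t\in G}\|\beta_g(\mu(t))-\mu(gt)\|_1<\e\quad\text{for }g\in F.
\end{equation}
Each $\sigma\in X_{\rm t}$ yields a \wstar-system $\M_\sigma=\pi_\sigma(\M)''$.
A separable tracial $G$-system is \emph{amenable} if all of these are amenable.
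\end{definition}

The constants $C_g$ do not depend on the system, so tracial ultraproducts of \wstar-systems are again \wstar-systems.
For a \wstar-system $N$ and $g\in G$, define the \emph{twisted center}
\[
Z_g(N)=\{v\in N\mid xv=v\beta_g(x)\text{ for all }x\in N\}.
\]
The group $\cU(N)$ acts unitarily on $L^2(N,\tau)$ by $y\mapsto wy\beta_g(w)^*$.
Let $E_g$ be the orthogonal projection onto the fixed vectors.
Then $E_g(y)$ is the unique fixed vector in the closed convex hull of the orbit of $y$.
In particular $E_g$ restricts to a norm contraction from $N$ onto $Z_g(N)$, which does not depend on $\tau$.
Note that $E_1$ is the center-valued trace.

\begin{lemma}\label{lem:E}
Let $(N,\tau,\beta)$ be a \wstar-system.
\begin{enumerate}
\item Given contractions $y_1,\dots,y_n\in N$, elements $g_1,\dots,g_n\in G$ and $r\geq 1$, there are $w_1,\dots,w_r\in\cU(N)$ with
\[
\sum_{i=1}^n\Big\|\frac1r\sum_{j=1}^rw_jy_i\beta_{g_i}(w_j)^*-E_{g_i}(y_i)\Big\|_2^2\leq\frac{2n}{r}.
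\]
\item $E_g$ is $Z(N)$-linear, $E_g(xy)=E_g(y\beta_g(x))$, and $\beta_h\circ E_g=E_{hgh^{-1}}\circ\beta_h$.
\item The map $E:N[G]\to N'\cap(N\rtimes G)$, $y\lambda_g\mapsto E_g(y)\lambda_g$, is unital and completely positive.
\item On a tracial ultraproduct of \wstar-systems, $E_g$ is computed entrywise.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The vector $(E_{g_i}(y_i))_i$ lies in the closed convex hull of the orbit of $(y_i)_i$ in $L^2(N)^{\oplus n}$.
Approximate it by a convex combination, and draw $r$ independent samples according to the weights.
The expected squared distance from the sample mean to the convex combination is at most $n/r$, which gives the claim.

(2) These identities follow from the description of $E_g$ by convex hulls.
It suffices to check the second one for unitary $x$.

(3) By (1), $E$ is a pointwise $\sigma$-weak limit of averages of maps $\Ad(w)$ with $w\in\cU(N)$.

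(4) For a bounded sequence $(y_n)_n$, the element $(E_g(y_n))_n$ belongs to the twisted center of the ultraproduct.
Since the bound in (1) does not depend on the algebra, it also belongs to the closed convex hull of the orbit of $(y_n)_n$.
\end{proof}

\begin{definition}\label{def:V}
Let $(\M,X,\alpha)$ be a tracial $G$-system.
For $\sigma\in X_{\rm t}$, write $E^\sigma$ for the map $E$ of $\M_\sigma$.
For $x\in\M[G]$, set
\[
[x]=\big(E^\sigma(\pi_\sigma(x))\big)_{\sigma\in X_{\rm t}}\in\prod_{\sigma\in X_{\rm t}}\M_\sigma\rtimes G.
\]
We let $V(\alpha)$ and $V_g(\alpha)$ be the norm closures of $\{[x]\mid x\in\M[G]\}$ and $\{[a\lambda_g]\mid a\in\M\}$, respectively.\footnote{If $\alpha$ extends to $\M_\sigma$, then $\sigma$ and $\tilde\sigma$ generate the same von Neumann algebra. So the definition does not depend on $\nu$ and agrees with the one in the introduction.}
The group $G$ acts on the operator system $V(\alpha)$ by $\lambda_h[x]\lambda_h^*=[\lambda_hx\lambda_h^*]$.
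A \emph{morphism} $V(\alpha)\to V(\beta)$ is an equivariant unital completely positive map that sends each $V_g(\alpha)$ into $V_g(\beta)$.
\end{definition}

By Lemma \ref{lem:E}(2), we have $[wxw^*]=[x]$ for all $w\in\cU(\M)$.

\begin{lemma}\label{lem:V}
Let $(\M,X,\alpha)$ and $(\cN,Y,\beta)$ be tracial $G$-systems.
\begin{enumerate}
\item $\|[a\lambda_g]\|\leq\|a\|_{2,X}$ for all $a\in\M$ and $g\in G$.
\item The states on $V_1(\alpha)$ are exactly the maps $[a]\mapsto\sigma(a)$ with $\sigma\in X$.
\item Every cocycle morphism $\Phi$ induces a morphism $V(\Phi):[x]\mapsto[\Phi(x)]$.
This is functorial and invariant under approximate unitary equivalence.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\sigma\in X_{\rm t}$ and $b\in\M_{\rm sa}$.
The norm of $E_1(b)\in\M_\sigma$ is the supremum of $|\sigma(zb)|$ over all positive central $z\in\M_\sigma$ with $\sigma(z)=1$.
The traces $\sigma(z\,\cdot\,)$ lie in $X$, because $X$ is a face.
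Conversely, by \eqref{eq:tempered} every trace in $X$ extends to a normal trace on some $\M_\sigma$ with $\sigma\in X_{\rm t}$.
Thus $\|[b]\|=\sup_{\sigma\in X}|\sigma(b)|$, and (2) follows from the Hahn--Banach theorem.
The Schwarz inequality gives $[a\lambda_g][a\lambda_g]^*\leq[aa^*]$, which proves (1).

For (3), let $\tau\in Y_{\rm t}$.
Then $\sigma=\tau\circ\varphi$ is tempered, and $\Phi$ extends to a normal $*$-homomorphism $\M_\sigma\rtimes G\to\cN_\tau\rtimes G$.
The map $E^\tau\circ\Phi$ is invariant under conjugation by $\cU(\M_\sigma)$ and is $\|\cdot\|_2$-continuous in each coefficient.
Hence $E^\tau\circ\Phi=E^\tau\circ\Phi\circ E^\sigma$ on $\M_\sigma[G]$.
It follows that $V(\Phi)$ is well-defined, unital and completely positive.
It is clearly graded and functorial.
Since unitary conjugation does not change classes, $V(\Phi)$ is equivariant and $V(\Ad(w)\circ\Phi)=V(\Phi)$.
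Together with (1), this gives the last claim.
\end{proof}

\section{Existence and uniqueness for von Neumann algebras}

This section is the technical core of the article.
We fix an amenable \wstar-system $(P,\sigma,\alpha)$ and an arbitrary \wstar-system $(N,\tau,\beta)$, and classify cocycle morphisms between them after tensoring the target with $\cR$.

\begin{definition}\label{def:character}
A \emph{character} of $P$ in $N$ is a family of linear maps $\chi_g:P\to Z_g(N)$, $g\in G$, with $\chi_1(1)=1$ and $\tau\circ\chi_1=\sigma$, that satisfies the following conditions.
Here we write $\chi(a\lambda_g)=\chi_g(a)$.
\begin{enumerate}[label=(C\arabic*)]
\item $\chi(lkl^{-1})=\beta_l(\chi(k))$ for all $k,l\in\widehat P$.
\item The matrix $\big(\chi_{g_jg_i^{-1}}(a_i^*a_j)\big)_{i,j}$ is positive for all $a_1,\dots,a_n\in P$ and $g_1,\dots,g_n\in G$.
\end{enumerate}
\end{definition}

Let $\Theta:P[G]\to N'\cap(N\rtimes G)$ be a graded, equivariant, unital completely positive map with $\tau\circ\Theta|_P=\sigma$ that is invariant under conjugation by $\cU(P)$.
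Then $\Theta(a\lambda_g)=\chi_g(a)\lambda_g$ defines a character.
Indeed, (C1) restates the two invariance properties.
The matrix in (C2) is obtained by conjugating the positive matrix $\big(\Theta(\lambda_{g_i}^*a_i^*a_j\lambda_{g_j})\big)_{i,j}$ with $\operatorname{diag}(\lambda_{g_i})$.
In particular, a cocycle morphism $\Phi$ with cocycle $y$ has a character, namely $\chi(k)=E_k(y_k)$, which comes from $\Theta=E\circ\Phi$.

The goal of the section is to prove the following two theorems.

\begin{theorem}[Existence]\label{thm:W-existence}
Let $\chi$ be a character of $P$ in $N$, let $K\Subset\widehat P$, and let $\e>0$.
Then there are unitaries $y_k\in N\vt\cR$, $k\in\widehat P$, such that
\[
\|y_k\beta_k(y_l)-y_{kl}\|_2<\e\quad\text{and}\quad\|E_k(y_k)-\chi(k)\otimes1\|_2<\e\qquad\text{for }k,l\in K.
\]
\end{theorem}

\begin{theorem}[Uniqueness]\label{thm:W-uniqueness}
Let $y$ and $y'$ be the cocycles of two cocycle morphisms $P\to N$ with the same character.
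For all $K\Subset\widehat P$ and $\e>0$, there is a unitary $w\in N\vt\cR$ such that
\[
\|wy_k\beta_k(w)^*-y'_k\|_2<\e\qquad\text{for }k\in K.
\]
\end{theorem}

The argument has three steps.
\begin{enumerate}
\item We consider representations of $P[G]$ on columns over $N$.
Averaging the range projection of a suitable column gives an almost invariant density $h$ that still remembers $\chi$ (Lemma \ref{lem:density}).
\item For existence, we apply this to the Stinespring representation of $\chi$.
The level sets of $h$ form an almost invariant projection, and we compress by it.
\item For uniqueness, we find columns for $y$ and $y'$ with almost equal Gram matrices.
Then $h^{1/2}$ yields an approximate intertwiner with matrix entries in $N$ (Lemma \ref{lem:related}), and random signs turn it into a unitary.
\end{enumerate}

\begin{notation}\label{not:columns}
Let $H$ be a Hilbert space, and let $\bN=N\vt\mathcal B(H)$ with its usual semifinite trace $\Tr$.
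Fix a rank one projection on $H$, view it as a projection $e\in\bN$, and identify $e\bN e$ with $N$.
The elements of $\bN e$ are called \emph{columns}.

A \emph{cocycle representation} of $P$ consists of a projection $q\in\bN$, a unital $*$-homomorphism $\pi:P\to q\bN q$, and partial isometries $W_g\in\bN$ from $\beta_g(q)$ to $q$, such that
\[
W_{gh}=W_g\beta_g(W_h)\quad\text{and}\quad\pi(\alpha_g(a))W_g=W_g\beta_g(\pi(a)).
\]
For $k=a\lambda_g\in\widehat P$, put $W_k=\pi(a)W_g$.
The formulas
\[
U_k\zeta=W_k\beta_k(\zeta)\quad\text{and}\quad\gamma_k(x)=W_k\beta_k(x)W_k^*
\]
define actions of $\widehat P$ on $q\bN e$ and on $q\bN q$.
They satisfy
\[
(U_k\zeta)^*(U_k\zeta')=\beta_k(\zeta^*\zeta')\quad\text{and}\quad\gamma_k(\zeta\zeta^*)=(U_k\zeta)(U_k\zeta)^*.
\]
A column $\xi\in q\bN e$ \emph{represents} a character $\chi$ if $\xi^*\xi=1$ and $E_k(\xi^*U_k\xi)=\chi(k)$ for all $k\in\widehat P$.
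\end{notation}

If $\xi$ represents $\chi$, then so does $U_l\xi$ for every $l\in\widehat P$.
Indeed, by Lemma \ref{lem:E}(2) and (C1),
\[
E_k\big((U_l\xi)^*U_kU_l\xi\big)=E_k\big(\beta_l(\xi^*U_{l^{-1}kl}\xi)\big)=\beta_l(\chi(l^{-1}kl))=\chi(k).
\]
Moreover, the projection $\xi\xi^*$ satisfies
\begin{equation}\label{eq:marginals}
\Tr(z\xi\xi^*)=\tau(z)\quad\text{and}\quad\Tr(\pi(b)\xi\xi^*)=\sigma(b)\qquad\text{for }z\in Z(N),\ b\in P.
\end{equation}

In the next lemma it is essential that the averaging scheme is chosen before the column.

\begin{lemma}\label{lem:density}
Let $\chi$ be a character, let $K\Subset\widehat P$, and let $\e>0$.
Then there are $k_1,\dots,k_n\in\widehat P$ and $z_1,\dots,z_n\in Z(N)_+$ with $\sum_iz_i=1$ and the following property.
For every cocycle representation and every column $\xi$ representing $\chi$, the positive contraction
\[
h=\sum_{i=1}^nz_i\gamma_{k_i}(\xi\xi^*)
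\]
satisfies $\|\gamma_k(h)-h\|_1<\e$ for all $k\in K$.
\end{lemma}
\begin{proof}
Choose $F\Subset G$ and $\mathcal F\Subset\cU(P)$ with $K\subseteq\{a\lambda_g\mid a\in\mathcal F,\ g\in F\}$.
It suffices to obtain the bound $\e/2$ for the elements $\lambda_g$ and $a$ separately.

The map $\chi_1:Z(P)\to Z(N)$ is unital, positive, equivariant and trace-preserving.
Applying it to weights for $P$, we obtain $\mu:G\to Z(N)_+$ that satisfies \eqref{eq:weights} for $F$ and $\e/2$.
Let $T$ be its support.
By Connes' theorem, $P$ is approximately finite-dimensional; see \cite{Co76} and \cite[Chapter XVI]{Ta}.
Hence there is a finite-dimensional unital subalgebra $D\subseteq P$ such that every $a\in\mathcal F$ has $\|\cdot\|_2$-distance less than $\e/(4|T|)$ from $\alpha_t(D)$, for every $t\in T$.
Let $\Delta\subseteq\cU(D)$ be a finite group that spans $D$.
We let $(k_i,z_i)$ run through the pairs $(\lambda_tf,\ \mu(t)/|\Delta|)$ with $t\in T$ and $f\in\Delta$.
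Then
\[
h=\sum_{t\in T}\mu(t)h_t,\qquad\text{where}\quad h_t=\frac1{|\Delta|}\sum_{f\in\Delta}\gamma_{\lambda_tf}(\xi\xi^*),\quad t\in G.
\]
Each $h_t$ satisfies \eqref{eq:marginals} in place of $\xi\xi^*$, and $\gamma_{\lambda_g}(h_t)=h_{gt}$.
For $g\in F$, this gives
\[
\|\gamma_{\lambda_g}(h)-h\|_1\leq\sum_{t\in G}\|\beta_g(\mu(t))-\mu(gt)\|_1<\e/2.
\]
Furthermore, $h_t$ commutes with $\pi(\alpha_t(D))$.
By \eqref{eq:marginals} and the Cauchy--Schwarz inequality, $\|[\pi(b),h_t]\|_1\leq2\|b\|_2$ for all $b\in P$.
For $a\in\mathcal F$, we conclude that
\[
\|\gamma_a(h)-h\|_1\leq\sum_{t\in T}\|[\pi(a),h_t]\|_1<\e/2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:W-existence}]
We first construct a column that represents $\chi$.
Consider the direct sum of copies of the algebraic tensor product $P\odot N$, indexed by $G$, and write its elementary tensors as $(a,g,x)$.
By (C2), the formula
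\[
\langle(a,g,x),(b,g',x')\rangle=x^*\chi_{g'g^{-1}}(a^*b)x'
\]
defines an $N$-valued semi-inner product.
Put
\[
\pi(c)(a,g,x)=(ca,g,x)\quad\text{and}\quad U_t(a,g,x)=(\alpha_t(a),tg,\beta_t(x)).
\]
Then $\pi$ is a unital $*$-representation by bounded operators.
By (C1), we have $\langle U_t\zeta,U_t\zeta'\rangle=\beta_t(\langle\zeta,\zeta'\rangle)$.
The self-dual completion of this module has the form $q\bN e$ for suitable $H$ and $q$, and its algebra of adjointable operators is $q\bN q$ \cite[Section 3]{Pa}.
The map $\zeta\mapsto U_t(\beta_t^{-1}(\zeta))$ is an $N$-linear bijection $\beta_t(q)\bN e\to q\bN e$ that preserves inner products.
It is therefore left multiplication by a partial isometry $W_t$.
This defines a cocycle representation, in which $\xi=(1,1,1)$ satisfies $\xi^*U_k\xi=\chi(k)$ for all $k$.

Let $\delta>0$, and let $h$ be given by Lemma \ref{lem:density} for $K'=K\cup K\cdot K$ and $\delta$.
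Fix a trace-preserving inclusion $L^\infty[0,1]\subseteq\cR$, and consider the projection
\[
p=\big(t\mapsto1_{(t,\infty)}(h)\big)\in\bN\vt L^\infty[0,1]\subseteq\bN\vt\cR.
\]
Then $(\operatorname{id}\otimes\tr)(p)=h$.
Both $h$ and $\gamma_k(h)$ have trace one, so \eqref{eq:Connes} gives
\[
\|\gamma_k(p)-p\|_2\leq\eta:=(2\delta^{1/2})^{1/2},\qquad k\in K'.
\]
By \eqref{eq:marginals}, we have $\Tr(zp)=\tau(z)=\Tr(ze)$ for every $z$ in $Z(N)$, which is the center of $\bN\vt\cR$.
Thus there is $s\in\bN\vt\cR$ with $s^*s=e$ and $ss^*=p$.
Define contractions $x_k=s^*U_ks\in N\vt\cR$.
Direct computation shows that
\[
1-x_kx_k^*=s^*(p-\gamma_k(p))s\quad\text{and}\quad x_k\beta_k(x_l)-x_{kl}=s^*(\gamma_k(p)-p)U_{kl}s.
\]
For $k\in K'$, both expressions have $\|\cdot\|_2$-norm at most $\eta$.
Let $y_k$ be a unitary from a polar decomposition of $x_k$.
Then $\|y_k-x_k\|_2\leq\eta$ for $k\in K'$, and hence
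\[
\|y_k\beta_k(y_l)-y_{kl}\|_2\leq(3+C_k^{1/2})\eta,\qquad k,l\in K.
\]

It remains to show that $E_k(x_k)=\chi(k)\otimes1$, since we may then take $\delta$ small.
Elements of $Z_k(N\vt\cR)$ commute with $1\otimes\cR$, so $Z_k(N\vt\cR)=Z_k(N)\otimes1$.
Let $v\in Z_k(N)$.
Every column $\zeta$ satisfies $\beta_k(\zeta)v^*=v^*\zeta$, and therefore
\[
\tau\big((\zeta^*U_k\zeta)v^*\big)=\Tr(W_kv^*\zeta\zeta^*).
\]
We apply this first to $s$ and then to the columns $\xi_i=U_{k_i}\xi$, which represent $\chi$.
This yields
\[
\tau(x_kv^*)=\Tr(W_kv^*p)=\Tr(W_kv^*h)=\sum_i\tau\big(z_i(\xi_i^*U_k\xi_i)v^*\big)=\tau(\chi(k)v^*).
\]
As $v$ was arbitrary, the claim follows.
\end{proof}

We turn to uniqueness.
The next lemma produces an equivariant version of the related tuples of \cite{Ha}.

\begin{lemma}\label{lem:related}
Let $y$ and $y'$ be as in Theorem \ref{thm:W-uniqueness}.
For all $K\Subset\widehat P$ and $\delta>0$, there are $x_1,\dots,x_r\in N$ with
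\[
\sum_ix_i^*x_i\leq1,\qquad\sum_ix_ix_i^*\leq1,\qquad\sum_i\|x_i\|_2^2>1-\delta,
\]
and $\sum_i\|y'_k\beta_k(x_i)y_k^*-x_i\|_2^2<\delta$ for all $k\in K$.
\end{lemma}
\begin{proof}
Let $\chi$ be the common character, and choose $k_i$ and $z_i$ by Lemma \ref{lem:density} for $K$ and $\delta/2$.
Let $S\Subset\widehat P$ consist of the elements $k_i$ and $kk_i$ with $k\in K$.
We take $m\geq|S|$ and write $o(1)$ for quantities that tend to zero as $m\to\infty$.

In $\bN=M_m(N)$ we have two cocycle representations with $q=1$, given by $W_k=y_k\otimes1$ and $W_k'=y_k'\otimes1$.
Objects belonging to the second one carry a prime.
For unitaries $w_1,\dots,w_m\in N$, the column $\xi=m^{-1/2}(w_1,\dots,w_m)^{\rm T}$ satisfies
\[
\xi^*U_k\xi=\frac1m\sum_{j=1}^mw_j^*y_k\beta_k(w_j).
\]
It thus represents $\chi$.
By Lemma \ref{lem:E}(1), we can arrange that $\|\xi^*U_k\xi-\chi(k)\|_2=o(1)$ for all $k\in S^{-1}S$.
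Choose $\xi'$ for $y'$ in the same way.

Let $L\in M_m(N)$ have the columns $U_s\xi$, $s\in S$, followed by zero columns, and define $L'$ likewise.
Since $(U_s\xi)^*U_t\xi=\beta_s(\xi^*U_{s^{-1}t}\xi)$, we have $\|L^*L-L'^*L'\|_1=o(1)$.
By \eqref{eq:PS}, it follows that $\||L|-|L'|\|_2=o(1)$.
Polar decomposition in the finite algebra $M_m(N)$ now provides a unitary $v$ with $\|vL-L'\|_2=o(1)$, that is,
\begin{equation}\label{eq:v}
\|vU_s\xi-U_s'\xi'\|_2=o(1),\qquad s\in S.
\end{equation}

Let $h$ and $h'$ be the densities associated with $\xi$ and $\xi'$, and set $x=vh^{1/2}$.
Put $\rho_k(b)=W_k'\beta_k(b)W_k^*$ for $b\in M_m(N)$.
Since $\rho_k(v)U_k\zeta=U_k'(v\zeta)$ for every column $\zeta$, we get
\[
(\rho_k(v)-v)U_{kk_i}\xi=U_k'\big(vU_{k_i}\xi-U'_{k_i}\xi'\big)+\big(U'_{kk_i}\xi'-vU_{kk_i}\xi\big).
\]
For $k\in K$, this has $\|\cdot\|_2$-norm $o(1)$ by \eqref{eq:v}.
We also have
\[
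\rho_k(x)=\rho_k(v)\gamma_k(h)^{1/2}\quad\text{and}\quad\gamma_k(h)\leq\sum_i(U_{kk_i}\xi)(U_{kk_i}\xi)^*.
\]
Using \eqref{eq:PS} and Lemma \ref{lem:density}, we obtain for $k\in K$ that
\begin{equation}\label{eq:x}
\|\rho_k(x)-x\|_2\leq\|(\rho_k(v)-v)\gamma_k(h)^{1/2}\|_2+\|\gamma_k(h)^{1/2}-h^{1/2}\|_2\leq o(1)+(\delta/2)^{1/2}.
\end{equation}

Let $\mathcal T:M_m(N)\to N$ be the sum of the diagonal entries, which is contractive for the $1$-norms.
We have $\mathcal T(\xi\xi^*)=1$ and $\mathcal T(\gamma_k(b))=y_k\beta_k(\mathcal T(b))y_k^*$.
Hence $\mathcal T(h)=1$, and likewise $\mathcal T(h')=1$.
Now $x^*x=h$, while $\|xx^*-h'\|_1=\|vhv^*-h'\|_1=o(1)$ by \eqref{eq:v}.
So $b=\mathcal T(xx^*)$ satisfies $\|b-1\|_1=o(1)$.
Let $c=\max(b,1)^{-1/2}\in N$, and put $\tilde x=(c\otimes 1)x$.
Then $\mathcal T(\tilde x^*\tilde x)\leq1$ and $\mathcal T(\tilde x\tilde x^*)=cbc\leq1$, and
\[
\|x-\tilde x\|_2^2=\tau((1-c)^2b)\leq\|b-1\|_1=o(1).
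\]
In view of \eqref{eq:x} and $\|x\|_2=1$, the matrix entries of $\tilde x$ have the required properties for large $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:W-uniqueness}]
We use Connes' $2\times2$ matrix trick.
Consider $M_2(N)\vt\cR$ with its normalized trace, again denoted $\tau$, and with the automorphisms
\[
\theta_k=\Ad(\operatorname{diag}(y_k,y'_k))\circ\beta_k,\qquad k\in K.
\]
Let $Q\subseteq(M_2(N)\vt\cR)^\omega$ be the von Neumann algebra of elements fixed by all of them.
It contains the matrix units $e_{11}$ and $e_{22}$.
A partial isometry in $Q$ from $e_{11}$ to $e_{22}$ has the form $w\otimes e_{21}$, where $w\in(N\vt\cR)^\omega$ is a unitary with $wy_k\beta_k(w)^*=y_k'$ for $k\in K$.
Since unitaries lift, it suffices to show that $e_{11}\sim e_{22}$ in $Q$.
Equivalently, we must show that $\tau(ze_{11})=\tau(ze_{22})$ for all $z\in Z(Q)$.

Let $\mathbb E=\operatorname{id}\otimes\tr:M_2(N)\vt\cR\to M_2(N)$.
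The algebra $Q$ contains $(1\otimes\cR)^\omega$, and $\|b-\mathbb E(b)\|_2\leq\sup_{w\in\cU(\cR)}\|[b,1\otimes w]\|_2$ for all $b$.
Therefore
\begin{equation}\label{eq:center}
Z(Q)\subseteq M_2(N)^\omega.
\end{equation}

For $n\geq1$, choose $x_1,\dots,x_r$ by Lemma \ref{lem:related} with $\delta=1/n$, and put $b_i=x_i\otimes e_{21}+x_i^*\otimes e_{12}$.
Let $r_i\in L^\infty[0,1]\subseteq\cR$ be independent symmetric random signs, and set $s_n=\sum_ib_i\otimes r_i$.
This element is self-adjoint and off-diagonal.
As the $r_i$ are orthonormal, we have $\mathbb E(s_n^2)=\sum_ib_i^2\leq1$ and
\[
\|\mathbb E(s_n^2)-1\|_1<1/n,\qquad\|\theta_k(s_n)-s_n\|_2^2<1/n\quad\text{for }k\in K.
\]
In the expansion of $\tau(s_n^4)$, only terms whose indices agree in pairs survive.
Since $|\tau(b_ib_jb_ib_j)|\leq\tau(b_i^2b_j^2)$, we get
\[
\tau(s_n^4)\leq3\sum_{i,j}\tau(b_i^2b_j^2)\leq3.
\]
For $R>0$, let $f(t)=\max(-R,\min(t,R))$.
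This function is bounded, odd and $1$-Lipschitz.
Hence $s=(f(s_n))_n$ is a self-adjoint off-diagonal element of $Q$.
Moreover, $\|s_n^2-f(s_n)^2\|_1\leq3/R^2$.
For $z\in Z(Q)$ and $i=1,2$, it now follows from \eqref{eq:center} that
\[
|\tau(ze_{ii}s^2)-\tau(ze_{ii})|\leq3\|z\|/R^2.
\]
On the other hand, $z$ commutes with $s$ and $e_{11}s=se_{22}$, so $\tau(ze_{11}s^2)=\tau(ze_{22}s^2)$.
Letting $R\to\infty$ completes the proof.
\end{proof}

\section{From one trace to all traces}

In this section we show how to assemble approximate solutions in the algebras $\cN_\tau\vt\cR$ into a uniform one.
For a tracial $G$-system $(\cN,Y,\beta)$, let $\cN^\omega$ be the quotient of $\ell^\infty(\cN)$ by the sequences with $\lim_{n\to\omega}\|x_n\|_{2,Y}=0$.

\begin{definition}
We call $\beta$ \emph{equivariantly McDuff} if for every $d\geq2$ there is a unital $*$-homomorphism from $M_d$ into the fixed point algebra of $\cN^\omega\cap\cN'$.
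\end{definition}

A \emph{$G$-$*$-polynomial over $\cN$} is a finite sum of products of elements of $\cN$, of variables $g\cdot x_j$, and of their adjoints.
It is evaluated by interpreting $g\cdot x_j$ as $\beta_g(x_j)$.

\begin{theorem}\label{thm:ltg}
Suppose that $\beta$ is equivariantly McDuff.
Let $p_1,\dots,p_n$ be $G$-$*$-polynomials over $\cN$, and let $\e>0$.
Assume that for every $\tau\in Y_{\rm t}$ there is a tuple $x$ of unitaries in $\cN_\tau\vt\cR$ with $\sum_i\|p_i(x)\|_2^2<\e$.
Then there is a tuple $x$ of unitaries in $\cN$ with
\[
\sup_{\tau\in Y}\ \sum_i\|p_i(x)\|_{2,\tau}^2<2\e.
\]
\end{theorem}
\begin{proof}
Write $b(x)=\sum_ip_i(x)^*p_i(x)$.
Let $\tau\in Y_{\rm t}$.
We apply Kaplansky's density theorem to the logarithms of the given unitaries.
This yields a tuple $x^\tau$ of exponentials of skew-adjoint elements in some $\cN\otimes M_{2^m}$ with $(\tau\otimes\tr)(b(x^\tau))<\e$.
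By compactness, there are finitely many such tuples $x^1,\dots,x^l$, with a common $m$, such that the continuous affine functions
\[
f_j(\tau)=(\tau\otimes\tr)(b(x^j))
\]
satisfy $\min_jf_j<\e$ on $Y_{\rm t}$.
The compact convex set $\{(f_j(\tau))_j\mid\tau\in Y_{\rm t}\}\subseteq\mathbb R^l$ is thus disjoint from $[\e,\infty)^l$.
A separating functional gives a convex combination with $\sum_j\kappa_jf_j<\e$ on $Y_{\rm t}$.
We may assume that $\kappa_j=d_j/d_0$ with integers $d_j\geq0$ and $d_0\geq 2$.

Let $d=2^md_0$.
Let $x$ be the block diagonal tuple in $\cN\otimes M_d$ in which $x^j$ occurs $d_j$ times.
Then $(\tau\otimes\tr)(b(x))=\sum_j\kappa_jf_j(\tau)<\e$ for $\tau\in Y_{\rm t}$.
By \eqref{eq:tempered},
\begin{equation}\label{eq:glued}
\max_{\tau\in Y}\,(\tau\otimes\tr)(b(x))<2\e.
\end{equation}

The McDuff property provides an equivariant $*$-homomorphism $\theta:\cN\otimes M_d\to\cN^\omega$ that extends the inclusion of $\cN$.
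The entries of $\theta(x)$ are exponentials, so they lift to sequences of unitaries.
Denote the resulting tuples by $x^{(r)}$, $r\in\mathbb N$.
Every sequence $(\tau_r)_r$ in $Y$ defines a limit trace on $\cN^\omega$.
Its composition with $\theta$ is a trace on $\cN\otimes M_d$, and hence equals $\tau\otimes\tr$ with $\tau=\lim_{r\to\omega}\tau_r\in Y$.
So \eqref{eq:glued} implies $\lim_{r\to\omega}\sup_{\tau\in Y}\tau(b(x^{(r)}))<2\e$, and a suitable $x^{(r)}$ does the job.
\end{proof}

\begin{remark}
Amenability plays no role in this proof.
In the setting of \cite[Theorem 4.2]{SW}, one can use the invariant projections provided by local equivariant property Gamma in place of the diagonal blocks.
The same convexity argument then shows that this theorem holds for all countable groups.
\end{remark}

\section{Classification}

We now prove Theorem \ref{thm:C} and deduce the isomorphism theorem.
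Until the end of the proof of Theorem \ref{thm:C}, we fix a separable amenable tracial $G$-system $(\M,X,\alpha)$, an equivariantly McDuff system $(\cN,Y,\beta)$, and a morphism $\Lambda:V(\alpha)\to V(\beta)$.
We also fix a countable dense $\alpha$-invariant subgroup $\Gamma\subseteq\cU(\M)$ and put $\widehat\Gamma=\Gamma\rtimes G\subseteq\widehat\M$.

By Lemma \ref{lem:V}(2), each $\tau\in Y$ determines a trace $\Lambda^*\tau\in X$, given by $(\Lambda^*\tau)(a)=\tau(\Lambda[a])$.
Since $\Lambda$ is equivariant, $\Lambda^*$ maps $Y_{\rm t}$ into $X_{\rm t}$.

\begin{definition}
Let $K\Subset\widehat\Gamma$ and $\e>0$.
A \emph{$(K,\e)$-model} of $\Lambda$ is a family $(y_k)_{k\in\widehat\Gamma}$ of unitaries in $\cN$ such that
\[
\|y_k\beta_k(y_l)-y_{kl}\|_{2,Y}<\e\quad\text{and}\quad\big\|[y_k\lambda_k]-\Lambda[k]\big\|<\e\qquad\text{for }k,l\in K.
\]
\end{definition}

If $(y_k)_k$ is a $(K,\e)$-model, then so is $(wy_k\beta_k(w)^*)_k$ for every $w\in\cU(\cN)$.

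\begin{lemma}\label{lem:models}
For all $K\Subset\widehat\Gamma$ and $\e>0$, there exists a $(K,\e)$-model of $\Lambda$.
\end{lemma}
\begin{proof}
Let $\delta>0$.
For $k\in K$, choose $c_k\in\cN$ with $\|[c_k\lambda_k]-\Lambda[k]\|<\delta$.

Fix $\tau\in Y_{\rm t}$ and put $\sigma=\Lambda^*\tau$.
Write the $\tau$-component of $\Lambda[a\lambda_g]$ as $\chi_g(a)\lambda_g$, where $\chi_g(a)\in Z_g(\cN_\tau)$.
The Schwarz inequality gives $\chi_g(a)\chi_g(a)^*\leq\chi_1(aa^*)$, and hence
\[
\|\chi_g(a)\|\leq\|a\|\quad\text{and}\quad\|\chi_g(a)\|_{2,\tau}\leq\|a\|_{2,\sigma}.
\]
So the maps $\chi_g$ extend to $\M_\sigma$ by Kaplansky's density theorem.
Conditions (C1) and (C2) hold on $\M$ by the argument following Definition \ref{def:character}, and they pass to $\M_\sigma$ by continuity.
Thus $\chi$ is a character of $\M_\sigma$ in $\cN_\tau$.

By Theorem \ref{thm:W-existence}, there are unitaries $y_k\in\cN_\tau\vt\cR$ with
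\[
\|y_k\beta_k(y_l)-y_{kl}\|_2<\delta\quad\text{and}\quad\|E_k(y_k-c_k)\|_2<2\delta\qquad\text{for }k,l\in K.
\]
By Lemma \ref{lem:E}(1), there are unitaries $w_1,\dots,w_r\in\cN_\tau\vt\cR$ such that
\[
\Big\|\frac1r\sum_{j=1}^rw_j(y_k-c_k)\beta_k(w_j)^*\Big\|_2<3\delta\qquad\text{for }k\in K.
\]
Here $r$ depends only on $|K|$, $\delta$ and the norms of the $c_k$, and not on $\tau$.

We may therefore apply Theorem \ref{thm:ltg} to the polynomials
\[
y_k\beta_k(y_l)-y_{kl}\quad\text{and}\quad\frac1r\sum_jw_j(y_k-c_k)\beta_k(w_j)^*,\qquad k,l\in K.
\]
We obtain unitaries $y_k,w_j\in\cN$ for which each of them has $\|\cdot\|_{2,Y}$-norm less than $5|K|\delta$.
The second polynomial defines the same element of $V(\beta)$ as $y_k-c_k$ after multiplication by $\lambda_k$.
By Lemma \ref{lem:V}(1), it follows that $\|[y_k\lambda_k]-\Lambda[k]\|<(5|K|+1)\delta$.
We take $\delta$ small and define the remaining $y_k$ arbitrarily.
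\end{proof}

\begin{lemma}\label{lem:stable}
For all $K\Subset\widehat\Gamma$ and $\e>0$, there are $K'\Subset\widehat\Gamma$ and $\delta>0$ with the following property.
For any two $(K',\delta)$-models $y,y'$ of $\Lambda$, there is $w\in\cU(\cN)$ with
\[
\|wy_k\beta_k(w)^*-y_k'\|_{2,Y}<\e\qquad\text{for }k\in K.
\]
\end{lemma}
\begin{proof}
Suppose that this fails.
Let $K_n\Subset\widehat\Gamma$ increase to $\widehat\Gamma$, and choose $(K_n,1/n)$-models $y^n$ and $y'^n$ that admit no such unitary.
By Theorem \ref{thm:ltg}, there are $\tau_n\in Y_{\rm t}$ such that
\begin{equation}\label{eq:far}
\sum_{k\in K}\|wy^n_k\beta_k(w)^*-y'^n_k\|_2^2\geq\e^2/4\qquad\text{for all }w\in\cU(\cN_{\tau_n}\vt\cR).
\end{equation}
Let $(N,\tau,\beta)$ be the tracial ultraproduct of the \wstar-systems $\cN_{\tau_n}$.
The unitaries $y_k=(y_k^n)_n$ and $y'_k=(y'^n_k)_n$ in $N$ satisfy \eqref{eq:cocycle} on $\widehat\Gamma$.
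By Lemma \ref{lem:E}(4), we have
\begin{equation}\label{eq:samechar}
E_k(y_k)=E_k(y'_k),\qquad k\in\widehat\Gamma.
\end{equation}

Put $\sigma=\lim_{n\to\omega}\Lambda^*\tau_n\in X_{\rm t}$.
Then $\tau(y_a)=\tau(y_a')=\sigma(a)$ for all $a\in\Gamma$.
Since $\Gamma$ generates $\M_\sigma$, the representations $a\mapsto y_a$ and $a\mapsto y_a'$ extend to trace-preserving normal embeddings $\M_\sigma\to N$.
Together with the unitaries $y_{\lambda_g}$ and $y'_{\lambda_g}$, these form cocycle morphisms.
By \eqref{eq:samechar}, linearity and continuity, they have the same character.

Theorem \ref{thm:W-uniqueness} now gives a unitary $w\in N\vt\cR$ with
\[
\sum_{k\in K}\|wy_k\beta_k(w)^*-y_k'\|_2^2<\e^2/4.
\]
We may assume that $w\in N\otimes M_{2^m}$ for some $m$.
Lifting $w$ to a sequence of unitaries in the algebras $\cN_{\tau_n}\otimes M_{2^m}$ contradicts \eqref{eq:far}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
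The cocycle of a cocycle morphism inducing $\Lambda$ is a $(K,\e)$-model for all $K$ and $\e$.
Since $\widehat\Gamma$ is dense in $\widehat\M$, Lemma \ref{lem:stable} shows that any two such morphisms are approximately unitarily equivalent.

For existence, let $K_n\Subset\widehat\Gamma$ increase to $\widehat\Gamma$.
Choose $(K_n',\delta_n)$ by Lemma \ref{lem:stable} for $(K_n,2^{-n})$.
We may assume that the sets $K_n'\supseteq K_n$ increase and that the $\delta_n$ decrease to zero.
By Lemma \ref{lem:models}, there are $(K_n',\delta_n)$-models $y^n$.
Conjugating them successively, we arrange that $\|y^{n+1}_k-y^n_k\|_{2,Y}<2^{-n}$ for $k\in K_n$.
The limits $y_k=\lim_ny_k^n$ are unitaries in $\cN$.
They satisfy \eqref{eq:cocycle} on $\widehat\Gamma$, and $[y_k\lambda_k]=\Lambda[k]$ by Lemma \ref{lem:V}(1).

In particular, $\tau(y_a)=(\Lambda^*\tau)(a)$ for all $a\in\Gamma$ and $\tau\in Y$.
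Thus a finite sum $\sum_ac_ay_a$ has the same $*$-moments under $\tau$ as $\sum_ac_aa$ has under $\Lambda^*\tau$.
It follows that $\varphi(\sum_ac_aa)=\sum_ac_ay_a$ is well-defined on the span of $\Gamma$, and that it is contractive for both the operator norms and the uniform $2$-norms.
Every element of $\M$ is a combination of four unitaries, and hence a bounded limit of elements of this span.
So $\varphi$ extends to a unital $*$-homomorphism $\M\to\cN$ with $\tau\circ\varphi=\Lambda^*\tau$ for $\tau\in Y$.
With $u_g=y_{\lambda_g}$, we obtain a cocycle morphism $\Phi$.
The maps $V(\Phi)$ and $\Lambda$ agree on the classes of $\widehat\Gamma$, which span a dense subspace by Lemma \ref{lem:V}(1).
\end{proof}

\begin{theorem}\label{thm:iso}
Let $(\M,X,\alpha)$ and $(\cN,Y,\beta)$ be separable, amenable, equivariantly McDuff tracial $G$-systems.
Then every isomorphism $\Lambda:V(\alpha)\to V(\beta)$ is induced by a cocycle conjugacy, which is unique up to approximate unitary equivalence.
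\end{theorem}
\begin{proof}
By Theorem \ref{thm:C}, there are cocycle morphisms $\Phi$ and $\Psi$ inducing $\Lambda$ and $\Lambda^{-1}$.
Moreover, any composition of unitary conjugates of $\Phi$ and $\Psi$, in either order, is approximately unitarily equivalent to the identity.
Fix dense sequences in $\widehat\M$ and $\widehat\cN$, and set $\Phi_1=\Phi$.
We inductively choose unitary conjugates $\Psi_n$ of $\Psi$ and $\Phi_{n+1}$ of $\Phi$, and finite sets $K_n\Subset\widehat\M$ and $L_n\Subset\widehat\cN$, such that
\[
d(\Psi_n\Phi_n(k),k)<2^{-n}\quad\text{for }k\in K_n,\qquad d(\Phi_{n+1}\Psi_n(l),l)<2^{-n}\quad\text{for }l\in L_n.
\]
We require that $K_n$ and $L_n$ contain the first $n$ terms of the dense sequences, that $\Phi_n(K_n)\subseteq L_n$, and that $\Psi_n(L_n)\subseteq K_{n+1}$.
All maps are contractive, so for $k\in K_n$ we get
\[
d(\Phi_{n+1}(k),\Phi_n(k))\leq d(k,\Psi_n\Phi_n(k))+d(\Phi_{n+1}\Psi_n\Phi_n(k),\Phi_n(k))<2^{1-n}.
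\]
Similarly, $d(\Psi_{n+1}(l),\Psi_n(l))<2^{1-n}$ for $l\in L_n$.
By completeness, both sequences converge pointwise.
Their limits are mutually inverse cocycle morphisms, and they induce $\Lambda$ and $\Lambda^{-1}$ by Lemma \ref{lem:V}(3).
Uniqueness is part of Theorem \ref{thm:C}.
\end{proof}

\section{Actions on $\cZ$-stable \cstar-algebras}

Let $A$ be a separable unital \cstar-algebra with $T(A)\neq\emptyset$, and write $\|\cdot\|_{2,u}=\|\cdot\|_{2,T(A)}$.
Its uniform tracial completion $\M_A$ is obtained by completing the bounded subsets of $A$ in this seminorm.
The pair $(\M_A,T(A))$ is a separable factorial tracially complete \cstar-algebra with the same tracial GNS closures as $A$ \cite[Definition 3.19, Proposition 3.23]{CCEGSTW}.
Every action on $A$ extends to $\M_A$.
By Lemma \ref{lem:V}(1), the classes of $A[G]$ are dense in $V(\alpha)$.

An action $\alpha:G\acts A$ is \emph{tracially amenable} \cite[Definition 2.2]{GGKNV} if there is a net of finitely supported maps $\zeta:G\to A$ with $\sum_t\zeta(t)^*\zeta(t)\leq1$ such that, for all $a\in A$ and $g\in G$, the elements
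\[
1-\sum_t\zeta(t)^*\zeta(t),\qquad\sum_t|\alpha_g(\zeta(t))-\zeta(gt)|^2,\qquad\sum_t|[a,\zeta(t)]|^2
\]
tend to zero in $\|\cdot\|_{2,u}$.
F{\o}lner sets show that every action of an amenable group has this property.
We use the following theorem, which was proved in \cite{OAI} for amenable groups acting on simple nuclear algebras.

\begin{theorem}[{\cite[Theorem B]{Ga1}}]\label{thm:McDuff}
Let $\alpha$ be a tracially amenable action of a countable discrete group on a separable unital $\cZ$-stable \cstar-algebra $A$ with $T(A)\neq\emptyset$.
Then for every $d\geq2$ there is a unital $*$-homomorphism $M_d\to(A^\omega\cap A')^{\alpha^\omega}$, where $A^\omega$ is the uniform tracial ultrapower.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Theorem \ref{thm:McDuff} and density, the action on $\M_A$ is equivariantly McDuff.
Let $\sigma\in T(A)$ be tempered.
Since $A$ is separable and nuclear, $A_\sigma$ is injective with separable predual.
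For $\zeta$ as above, put $\mu(t)=E_1(\zeta(t)^*\zeta(t))\in Z(A_\sigma)_+$.
By the Cauchy--Schwarz inequality,
\[
\sum_t\|\alpha_g(\mu(t))-\mu(gt)\|_1\leq2\,\sigma\Big(\sum_t|\alpha_g(\zeta(t))-\zeta(gt)|^2\Big)^{1/2}\longrightarrow0.
\]
The defect $1-\sum_t\mu(t)$ is positive and tends to zero in $\|\cdot\|_1$.
Adding it to $\mu(1)$ gives weights as in \eqref{eq:weights}.
So the tracial $G$-system $\M_A$ is amenable, and the same applies to $\M_B$.
The theorem now follows from Lemma \ref{lem:V}(3) and Theorem \ref{thm:iso}.
\end{proof}

\begin{remark}\label{rem:special}
Suppose that $Z_g(A_\sigma)\neq0$.
Then $\alpha_g$ is inner on a non-zero central summand of $A_\sigma$, and hence in the GNS representation of an $\alpha_g$-invariant trace.
For a strongly outer action, we thus have $V_g(\alpha)=0$ whenever $g\neq1$.
In this case $V(\alpha)$ is just the action on $T(A)$.

If instead $A$ has a unique trace, then $\M_A=\cR$.
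The space $Z_g(\cR)$ is one-dimensional when $\alpha_g$ is inner on $\cR$, and zero otherwise.
So $V(\alpha)$ is a twisted group \cstar-algebra of the inner part of the action.
Its graded multiplication and its $G$-action are the two components of the characteristic invariant of \cite{Jo,Oc}.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:D}(1)]
We first identify the state space of $V(\alpha)$ with $S(\alpha)$.
The map $x\mapsto[x]$ extends to a unital completely positive map $A\rtimes G\to V(\alpha)$ with dense range.
It embeds the state space of $V(\alpha)$ into $S(\alpha)$.
Conversely, let $\rho\in S(\alpha)$.
By \eqref{eq:tempered}, there is a tempered trace $\sigma$ with $\rho|_A\leq2\sigma$, so that $|\rho(a\lambda_g)|^2\leq2\|a\|^2_{2,\sigma}$.
Hence $\rho$ extends to an $A_\sigma$-central functional on $A_\sigma[G]$ that is $\|\cdot\|_2$-continuous in each coefficient and satisfies $\rho(x^*x)\geq0$.
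It follows that $\rho=\rho\circ E^\sigma$.
As $G$ is amenable, the universal \cstar-norm on $A_\sigma[G]$ is the norm of $A_\sigma\rtimes G$.
Therefore $|\rho(x)|\leq\|[x]\|$ for $x\in A[G]$, and $\rho$ defines a state on $V(\alpha)$.

Next we show that the $*$-algebra $D=\sum_gZ_g(A_\sigma)\lambda_g$ is commutative.
It commutes with $A_\sigma$, so its part $Z(A_\sigma)$ of neutral degree is central in $D$.
For homogeneous $b\in D$, both $b^*b$ and $bb^*$ are central, and thus $(b^*b)^2=(b^*b)(bb^*)=(bb^*)^2$.
So $b$ is a central multiple of a homogeneous normal partial isometry with central support.
Let $v$ and $v'$ be two such partial isometries, of degrees $g$ and $g'$.
After cutting by the product of their supports, they are unitaries in a common corner.
Choose integers $i,j$ such that $g^ig'^j$ generates $\langle g,g'\rangle$.
Comparing degrees, we see that $v$ and $v'$ are central multiples of powers of $v^iv'^j$.
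Hence they commute.

So $V(\alpha)$ lies in a commutative \cstar-algebra.
It is therefore the space of continuous affine functions on $S(\alpha)$, with the pointwise matrix order.
The $V_g(\alpha)$ are the spectral subspaces of the dual action, and the claim follows from Theorem \ref{thm:B}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:D}(2)]
The condition is clearly necessary.
If it holds, then Theorem \ref{thm:B} gives a cocycle conjugacy $(\varphi,u)$ with $[u_g\lambda_g]=[\lambda_g]$ for all $g$.
Put $\cN=\M_B$ and $Y=T(B)$.
It suffices to find $w\in\cU(\cN)$ with $wu_g\beta_g(w)^*=1$ for all $g$, since then $\Ad(w)\circ\varphi$ is equivariant.

Suppose that $\max_g\|u_g-1\|_{2,Y}\leq\delta$, where $\delta>0$.
We claim that for every $\eta>0$ there is $w\in\cU(\cN)$ with
\[
\|w-1\|_{2,Y}\leq5\delta\quad\text{and}\quad\max_g\|wu_g\beta_g(w)^*-1\|_{2,Y}<\eta.
\]
The conjugated cocycle has the same classes in $V(\beta)$.
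So we can iterate the claim with $\eta=2^{-n}$, and the resulting product of unitaries converges to the desired one.

To prove the claim, fix $\tau\in Y_{\rm t}$.
Let $Q$ be the fixed point algebra of the action $\Ad(\operatorname{diag}(u_g,1))\circ\beta_g$ on $M_2(\cN_\tau\vt\cR)$.
The cocycles $u$ and $1$ define cocycle morphisms $\mathbb C\to\cN_\tau$ with the same character.
Averaging the unitaries from Theorem \ref{thm:W-uniqueness} over $G$, we obtain contractions $v_n\in Q$ with $v_n^*v_n\to e_{11}$ and $v_nv_n^*\to e_{22}$ in $\|\cdot\|_2$.
Hence $e_{11}\sim e_{22}$ in $Q$.
The contraction $x=|G|^{-1}\sum_gu_g^*$ satisfies $x\otimes e_{21}\in Q$ and $\|x-1\|_2\leq\delta$.
As $Q$ is finite, we can write $x=w|x|$ for a unitary $w$ with $w\otimes e_{21}\in Q$.
Then $wu_g\beta_g(w)^*=1$, and
\[
\|w-1\|_2\leq\|1-x^*x\|_2+\|x-1\|_2\leq3\delta.
\]
Now apply Theorem \ref{thm:ltg} with $\e=10\delta^2$ to the polynomials $w-1$ and $R(wu_g\beta_g(w)^*-1)$, $g\in G$, where $R>5\delta/\eta$.
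This proves the claim.
\end{proof}

We close with the example announced in the introduction.
It also shows why the invariant has to be an operator system rather than an algebra.

\begin{example}\label{ex:continuum}
Let $\Omega=\mathbb N\cup\{\infty\}$ be the one-point compactification, let $D=\bigotimes_{n\geq1}M_n$, and let $A=C(\Omega,D)$.
Given $c\in[0,1]$, choose self-adjoint unitaries $s_n$ in the $n$-th tensor factor of $D$ with $\tr(s_n)\to c$, and set $s_\infty=1$.
Since $(s_n)_n$ is a central sequence, the formula $\alpha^c(a)(j)=s_ja(j)s_j$ defines an action of $\mathbb Z/2$ on $A$.
It fixes all traces and is inner in the GNS representation of every extremal trace.
So neither the action on $T(A)$ nor the characteristic invariants depend on $c$.

Let $\lambda$ be the unitary of the non-trivial group element.
In the fibre over $j\in\Omega$, the twisted center is $\mathbb Cs_j$, and $s_j\lambda$ is a self-adjoint unitary with spectrum $\{\pm1\}$.
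Thus $[a+b\lambda]$ can be identified with the function
\[
(j,\pm)\mapsto\tr(a(j))\pm\tr(b(j)s_j)
\]
on $\Omega\times\{\pm\}$.
We have $\tr(b(n)s_n)\to c\tr(b(\infty))$, and finitely many values can be altered freely.
Hence $V(\alpha^c)$ is the space of all bounded functions $f$ on $\Omega\times\{\pm\}$ with
\[
\lim_{n\to\infty}f(n,\pm)=\frac{1\pm c}2f(\infty,+)+\frac{1\mp c}2f(\infty,-).
\]
Every state is a countable convex combination of point evaluations in a unique way, so these are the pure states.
They accumulate exactly at the states on the right hand side, and the weights $(1\pm c)/2$ determine $c$.
The completions of the actions $\alpha^c$ are therefore pairwise not cocycle conjugate.
For $c<1$, the set of pure states is not closed, so the function system $V(\alpha^c)$ is not isomorphic to a \cstar-algebra.
\end{example}

\end{document}
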